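\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\acl{\operatorname{acl}}
\def\alg{\operatorname{alg}}
\def\tp{\operatorname{tp}}
\def\loc{\operatorname{loc}}
\def\trdeg{\operatorname{trdeg}}
\def\gal{\operatorname{Gal}}
\def\pic{\operatorname{Pic}}
\def\nil{\operatorname{Nil}}
\def\dv{\operatorname{div}}
\def\inn{\operatorname{int}}
\def\ob{\operatorname{ob}}
\def\acfa{\operatorname{ACFA}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Aff}{\mathbb A}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\n}{\mathbf n}
\newcommand{\dto}{\dashrightarrow}
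\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}

\title{Nilsystems for algebraic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A structure theorem is proved for the algebraic relations among the iterates of a rational dynamical system $(V,\phi)$, of any dimension, in characteristic zero and without nonconstant invariant rational functions. There is a canonical factor of $(V,\phi)$ that accounts for every relation of bounded degree among $\phi^{n_1},\dots,\phi^{n_r}$ as soon as the $n_i$ are far apart. The systems that occur as such factors are classified in terms of unipotent automorphisms of bundles over abelian varieties. This is a counterpart in algebraic dynamics of the structure theorem of Host--Kra and Ziegler. As one application, if $(V^2,\phi)$ has no nonconstant invariant rational function then $\phi$ is mixing of all orders for the Zariski topology. The proofs use binding groups and the trichotomy theorem for $\acfa_0$.
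\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
Let $k$ be an algebraically closed field of characteristic zero, and let $(V,\phi)$ be a \emph{rational dynamical system} over $k$, that is, an irreducible variety with a dominant rational self-map. We assume throughout that $(V,\phi)$ has no nonconstant invariant rational functions. Our subject is algebraic dependence among the iterates of $\phi$. As this is a birational matter we take $V$ affine, with fixed co-ordinates.

\begin{definition}
A \emph{relation at} $\n=(n_1,\dots,n_r)\in\NN^r$ is a polynomial function $P$ on $V^r$ such that
\[
P\big(\phi^{n_1}(x),\dots,\phi^{n_r}(x)\big)=0
\]
identically in $x$. A \emph{factor} is a dominant equivariant rational map $\nu:(V,\phi)\dto(N,\phi_N)$. The relation $P$ \emph{comes from} this factor if it vanishes on
\[
\nu^{-1}\big(\phi_N^{n_1}(z)\big)\times\dots\times\nu^{-1}\big(\phi_N^{n_r}(z)\big)
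\]
for general $z\in N$.
\end{definition}

Nearby iterates satisfy relations of small degree, and any two iterates satisfy relations of some degree. The problem is to find the relations whose degree stays bounded while the gaps $|n_i-n_j|$ grow. These are the addition laws of $\phi$.

One source of them is understood. If $\phi$ is translation by $\delta$ on an algebraic group then $\phi^n(x)-x=n\delta$ has bounded degree. By Bell, Moosa and Satriano~\cite{bms}, and by the binding group theorem of Kamensky and Moosa~\cite{km}, all interaction of $(V,\phi)$ with trivial dynamics passes through such a \emph{translational} factor. But there are other sources. Consider $\phi(u,v)=(qu,uv)$ with $q\in k^\times$ not a root of unity. Its maximal translational factor is given by $u$, and yet $v_n:=v\circ\phi^n$ satisfies
\[
v_0\,v_{2n}=q^{n^2}v_n^2 .
\]
The Somos-4 recurrence, which is solved by the Weierstrass sigma function~\cite{hone}, behaves similarly. We isolate what these examples have in common.

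\begin{definition}\label{def:nil}
A function $a\in k(V)$ is \emph{nil} if there are $r$ and $D$ such that, for every $n\geq1$, the functions $a,a\circ\phi^n,\dots,a\circ\phi^{rn}$ satisfy a nonzero polynomial over $k$ of degree at most $D$. The nil functions form a difference subfield of $k(V)$, and we call the corresponding factor the \emph{nilfactor}.
\end{definition}

The definition mentions only arithmetic progressions. Our main result is that the nilfactor governs every pattern of times.

\begin{theorem}\label{thm:main}
For all $r$ and $D$ there is $M$ such that, whenever $|n_i-n_j|>M$ for all $i\neq j$, every relation at $(n_1,\dots,n_r)$ of degree at most $D$ comes from the nilfactor of $(V,\phi)$.
\end{theorem}

Note that the coefficients of the relation may depend on $\n$. The second half of the structure theorem says what nilfactors are.

\begin{definition}\label{def:theta}
Let $Y\to A$ be a torsor under a torus $T$ over an abelian variety~$A$. An automorphism of $Y$ is \emph{unipotent} if it covers an affine map of $A$ with unipotent linear part, and conjugates the action of $T$ by a unipotent automorphism $\eta$ of $T$. Suppose we have such an automorphism, without nonconstant invariant rational functions. Lift the affine map to the universal vector extension $A^\natural$ of $A$, and let $\psi$ be the resulting automorphism of
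\[
W=(Y\times_AA^\natural)\times\Aff^1
\]
that acts on the last co-ordinate by $t\mapsto t+1$. We call $(W,\psi)$ a \emph{theta system}. It is \emph{translational} if $Y$ is a semiabelian variety on which the automorphism is a translation.
\end{definition}

\begin{theorem}\label{thm:class}
The following are equivalent:
\begin{itemize}
\item[(i)] $(V,\phi)$ is its own nilfactor.
\item[(ii)] For each $a\in k(V)$ there is a single nonzero polynomial $P$ over $k$ with $P(a,a\circ\phi^n,\dots,a\circ\phi^{rn})=0$ for all $n$.
\item[(iii)] For some $m\geq1$, and over some algebraically closed extension of $k$, the system $(V,\phi^m)$ is a factor of a theta system.
\end{itemize}
\end{theorem}

Both theorems are proved in Section~\ref{sect:structure}. Theorem~\ref{thm:class} can be read as a discrete, higher order form of Weierstrass's characterisation of the functions with an algebraic addition theorem.

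Let us discuss the precedents. In ergodic theory, Host and Kra~\cite{hk} and Ziegler~\cite{ziegler} showed that correlations along arithmetic progressions are governed, on average, by nilsystems. The translational factor of~\cite{bms,km} corresponds to the first of their factors, that of Kronecker, and theta systems play the role of nilmanifolds. Theorem~\ref{thm:main} says more than the analogy predicts, since a weakly mixing measure preserving system need not be mixing. In algebraic dynamics, asking which tuples of iterates lie on a given subvariety is a dynamical Mordell--Lang problem with several time parameters. Such problems were raised by Ghioca, Tucker and Zieve~\cite{gtz}, and Scanlon and Yasufuku~\cite{sy} showed that the answer can be as complicated as an exponential-polynomial equation. Theorem~\ref{thm:main} reduces the problem, for a generic starting point and large gaps, to factors of theta systems.

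The proof views the iterates $\phi^n(x)$, for nonstandard integers $n$, as so many solutions of the one difference equation $\sigma(x)=\phi(x)$. The model theory of difference fields~\cite{acfa} has been used to study dependence among solutions in~\cite{ch1,ch2,ms,km2}. By a domination argument of Palac\'in and Wagner~\cite{pw}, any dependence not explained by a given theta system already appears one level above it. A one-based level is excluded by the trichotomy theorem and Kronecker's theorem on roots of unity. A level that is internal to the fixed field is reduced, through its binding group, to a cocycle in a commutative group. The geometric heart of the paper, Proposition~\ref{prop:cocycle}, shows that such a cocycle defines a larger theta system.

\subsection{Applications}
The following are proved in Section~\ref{sect:applications}. First, recall from~\cite[Corollary~B]{bms} that if $(V^2,\phi)$ has no nonconstant invariant rational functions then neither does any cartesian power. The same hypothesis has a much stronger consequence.

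\begin{theorem}[Mixing of all orders]\label{thm:mixing}
The following are equivalent:
\begin{itemize}
\item[(i)] $(V^2,\phi)$ has no nonconstant invariant rational functions.
\item[(ii)] For all $r$ and $D$ there is $M$ such that there is no nonzero relation of degree at most $D$ at any $\n\in\NN^r$ whose gaps all exceed $M$.
\end{itemize}
\end{theorem}

For automorphisms of compact connected abelian groups, compare Schmidt and Ward~\cite{sw}. Next, the part of the nilfactor above the translational factor is visible only when the times satisfy a small linear equation.

\begin{theorem}\label{thm:free}
For all $r$ and $D$ there is $M$ with the following property. Suppose $|\sum b_in_i|>M$ for every nonzero $b\in\ZZ^r$ with $\sum b_i=0$ and all $|b_i|\leq M$. Then every relation at $\n$ of degree at most $D$ comes from the maximal translational factor.
\end{theorem}

Finally, these results specialise to algebraic starting points.

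\begin{theorem}\label{thm:points}
Let $k=\QQ^{\alg}$ and let $P$ be a polynomial function on $V^r$. There are $M$ and a Zariski dense set of $x\in V(k)$, with well-defined forward orbits, such that whenever $P(\phi^{n_1}(x),\dots,\phi^{n_r}(x))=0$ and all gaps of $\n$ exceed $M$, then $P$ is a relation at $\n$ coming from the nilfactor. In particular, under the conditions of Theorem~\ref{thm:mixing} there are no such $\n$ unless $P=0$.
\end{theorem}

\subsection{A word about scope}
The set of points in Theorem~\ref{thm:points} depends on $P$. We do not prove the dynamical Mordell--Lang conjecture for an arbitrary starting point, nor the Zariski dense orbit conjecture. The bounds $M$ are obtained by compactness and are not effective. Characteristic zero is used throughout.

\subsection{Plan of the paper}
Section~\ref{sect:mt} sets up nonstandard iterates and the model theory we need. Section~\ref{sect:theta} is about the geometry of theta systems. The structure theorem occupies Section~\ref{sect:structure}, and the applications Section~\ref{sect:applications}.

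\subsection{Conventions}
A difference field is \emph{closed} if it is algebraically closed and $\sigma$ is surjective. We write $\ind$ for algebraic independence of the closed fields generated; this is nonforking independence in $\acfa_0$. We write $\loc$ for the Zariski locus. Two standard facts are used without comment. A difference field is linearly disjoint, over its own fixed field, from the fixed field of any extension. And each element of the canonical base of a tuple over a closed field $F$, by which we mean the field of definition of its difference locus, lies in the difference field generated by finitely many independent $F$-conjugates of the tuple. For both, see~\cite[\S\S1,2]{ch2}.

\bigskip
\section{The model theory of distant iterates}\label{sect:mt}

\subsection{Admissible fields}
A closed field $F$ is \emph{admissible} if its fixed field $k$ is algebraically closed and $\trdeg(F/k)$ is finite. A periodic element is algebraic over the fixed field, so every power of $\sigma$ also has fixed field $k$. By a \emph{subfield} of $F$ we mean a closed difference subfield containing $k$. The main example is $F=k(V)^{\alg}$ with any extension $\sigma$ of $\phi^*$. It is admissible because the minimal polynomial over $k(V)$ of a fixed element has invariant coefficients.

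An \emph{enlargement} of $F$ is an admissible field $(F',\sigma')$, of finite transcendence degree over $F$, such that $\sigma'$ extends $\sigma^m$ for some $m\geq1$. Its fixed field $k'$ may be larger than~$k$. On passing to an enlargement we usually rename $\sigma'$ and $k'$ as $\sigma$ and $k$, and replace each subfield $E$ by $(Ek')^{\alg}$.

\begin{lemma}\label{lem:enlarge}
Suppose $F$ is admissible and $Q\supseteq F$ is a difference field that is finitely generated over $F$ as a field. Then some power of $\sigma$ extends from $Q$ to $Q^{\alg}$ so as to make $Q^{\alg}$ an enlargement of $F$.
\end{lemma}

\begin{proof}
The field $k_1$ of periodic elements of $Q$ is linearly disjoint from $F$ over $k$. So it is finitely generated over $k$, and fixed by some $\sigma^m$. It is relatively algebraically closed in $Q$. Hence $Q\otimes_{k_1}k_1^{\alg}$ is a field, in which $\sigma^m\otimes1$ has fixed field $k_1^{\alg}$. Any extension to $Q^{\alg}$ has the same fixed field.
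\end{proof}

\subsection{Nonstandard iterates}
Fix a nonprincipal ultrafilter on $\NN$, and denote ultrapowers by a star. Let $F$ be admissible. Then $F^*$ is a closed field with fixed field $C:=k^*$. Each $n\in\ZZ^*$ gives a $C$-automorphism $\sigma^n$ of $F^*$ that commutes with~$\sigma$. For $a\in F$ and subfields $E\subseteq F$ we write
\[
a_n:=\sigma^n(a),\qquad E_n:=\sigma^n(E).
\]
As $F\ind_EE^*$, we have $F_n\ind_{E_n}E^*$. If $n$ is infinite then
\begin{equation}\label{eq:meet}
F\cap F_n=k,
\end{equation}
because $a=b_n$ with $a,b\in F$ gives $a=\sigma^m(b)$ for two different integers $m$.

Call $\n\in(\ZZ^*)^r$ \emph{sparse} if all the $n_i-n_j$ with $i\neq j$ are infinite. Call it \emph{free} if $\sum b_in_i$ is infinite for all nonzero $b\in\ZZ^r$ with $\sum b_i=0$. Set
\[
B(E):=(C\,E_{n_1}\cdots E_{n_r})^{\alg}\subseteq E^*.
\]

\begin{definition}
Given subfields $E\subseteq S$, we say that $E$ \emph{controls $S$ at $\n$} if the fields $S_{n_1},\dots,S_{n_r}$ are independent over $B(E)$. Equivalently, together they have transcendence degree $r\cdot\trdeg(S/E)$ over $B(E)$.
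\end{definition}

In that case $a_{n_1},\dots,a_{n_r}$ are algebraically independent over $C$ for each $a\in S\setminus E$. Changing the $n_i$ by standard integers changes none of the fields in the definition. So, on passing to an enlargement, we may suppose the $n_i$ divisible by $m$ and regard $\n/m$ as a tuple for $\sigma^m$. We do this silently. Counting transcendence degrees gives:

\begin{lemma}\label{lem:mono}
Suppose $E\subseteq S$ are subfields of $F$, and $E'\supseteq E$ is a subfield of an enlargement with $S\ind_EE'$. If $E'$ controls a field containing $S$ at $\n$, then $E$ controls $S$ at $\n$.\qed
\end{lemma}

Let $\nil(F)$ be the set of $a\in F$ such that $C(a_{jn}:j\in\ZZ)$ has finite transcendence degree over $C$ for each $n\in\ZZ^*$. It is clearly a subfield. The condition at $n$ holds as soon as $a,a_n,\dots,a_{rn}$ are dependent over $C$ for some $r$. So, by \L o\'s's theorem, for $a\in k(V)$ this agrees with Definition~\ref{def:nil}.

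\subsection{The first level}
Let $L$ be closed and let $A$ be a torus or an abelian variety over $L$. We call a Zariski generic point $h$ of $A$ \emph{modular over $L$} if $\tp(h/L)$ is minimal and one-based, and $\loc(h,\sigma h/L)$ is a coset of an algebraic subgroup of $A\times A^\sigma$ whose two projections are isogenies.

\begin{fact}\label{fact:tri}
In $\acfa_0$ the following hold.
\begin{itemize}
\item[(a)] A minimal type is either almost internal to the fixed field or one-based. One-based types are closed under extension and concatenation, and are orthogonal to all types analysable in the fixed field.
\item[(b)] If $\tp(y/E)$ is minimal, one-based and nontrivial, then there are a closed $L\supseteq E$ with $y\ind_EL$, and $h$ modular over $L$, such that $\acl(Ly)=L(h)^{\alg}$.
\item[(c)] If $h_1,\dots,h_s$ are modular over $L$ then $\loc(h_1,\dots,h_s/L)$ is a coset of an algebraic subgroup.
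\end{itemize}
\end{fact}

For (a) see~\cite[\S4]{acfa} and~\cite[\S1]{ch2}. Part (b) is~\cite[5.12]{acfa}, once a generic $h$ of the definable group given there is replaced by a translate of $(h,\sigma h,\dots,\sigma^mh)$. Part (c) is the theorem of Hrushovski and Pillay on one-based groups~\cite{hp}; see~\cite[\S5]{acfa}.

Let $E\subseteq F$ be closed fields with $\trdeg(F/E)$ finite. Let $F^{\inn}$ be the largest closed field between them that is almost internal to the fixed field over $E$. Let $F^{\ob}$ be the closed field generated over $E$ by the tuples in $F$ whose type over $E$ is minimal and one-based.

\begin{lemma}\label{lem:int}
\begin{itemize}
\item[(a)] If $L\ind_EF$ and $c$ is a tuple of fixed elements, then $F\ind_{F^{\inn}}Lc$.
\item[(b)] $F^{\inn}=E(b)^{\alg}$ for some $b$ whose quantifier-free type over $E$ is rational and quantifier-free internal to the fixed field, in the sense of~\cite{km}.
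\end{itemize}
\end{lemma}

\begin{proof}
Let $b$ be a finite tuple from the canonical base of $Lc$ over $F$. Then $b$ lies in $L'(c')$, where $L'$ is a closed field independent from $F$ over $E$ and $c'$ is a finite tuple of fixed elements. So $b$ is quantifier-free internal, which gives (a). The difference field generated by $b$ over $E$ lies in $L'(c')$ and is linearly disjoint from $L'$ over $E$, so it is finitely generated as a field. For (b), apply this to $L$ and $c$ with $F^{\inn}\subseteq\acl(Lc)$.
\end{proof}

The next lemma and its proof are from~\cite[\S3]{pw}.

\begin{lemma}\label{lem:dom}
If $D\ind_EF^{\inn}F^{\ob}$ then $D\ind_EF$.
\end{lemma}

\begin{proof}
Suppose $D$ and $F$ are dependent over $E$. Passing to a canonical base, we may assume that $D$ is closed and of finite transcendence degree over $E$. Take a semi-minimal analysis $E=D_0\subseteq\dots\subseteq D_l=D$, and the least $j$ for which $D_j$ depends on $F$. Let $E'\subseteq F$ be the closed field generated over $E$ by the canonical base of $D_j$ over $F$. Then $E'$ depends on $D$. It lies in the closure of finitely many independent $F$-conjugates of $D_j$, and the corresponding conjugates of $D_{j-1}$ are jointly independent from $F$ over $E$. So $E'$ is almost internal to the conjugates of one minimal type.

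If that type is not one-based then $E'\subseteq F^{\inn}$. Otherwise, choose $L\ind_EE'$ and one-based minimal $c_1,\dots,c_s$ over $L$, with $E'\subseteq\acl(Lc_1\dots c_s)$ and $s$ least. Then each $c_i\in\acl(LE')$. By one-basedness the fields $E'\cap\acl(Lc_i)$ have rank one over $E$ and together generate $E'$ as a closed field. So $E'\subseteq F^{\ob}$.
\end{proof}

For admissible $F$, let $I(F)$ denote $F^{\inn}$ taken over $k$. By Lemma~\ref{lem:int}(b) and~\cite[Theorem~5.1]{km}, it is the algebraic closure of the function field of a translational system. As there are no nonconstant invariants, Rosenlicht's theorem gives a dense orbit for the closure of the group generated by the translation. Therefore
\begin{equation}\label{eq:kron}
I(F)=k(g)^{\alg},\qquad \sigma g=g+\delta,
\end{equation}
where $g$ is generic in a connected commutative algebraic group over $k$, and every nonzero multiple of $\delta$ generates a dense subgroup. We can now deal with pairs.

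\begin{proposition}\label{prop:pairs}
If $F$ is admissible and $n$ is infinite, then $F\ind_kF_n$ and $F\ind_{I(F)}CF_n$.
\end{proposition}

\begin{proof}
Let $I=I(F)$, and let $S=F^{\ob}$ over $k$. The set of times at which an orbit of an automorphism meets a subvariety is a finite union of points and arithmetic progressions~\cite{bgt}. So, in~\eqref{eq:kron}, a proper subvariety contains only finitely many multiples of $\delta$. Thus the $C$-point $g_n-g=n\delta$ is generic over $k$, and $I\ind_kI_n$. One-basedness and~\eqref{eq:meet} give $S\ind_kS_n$. By orthogonality $IS\ind_kI_nS_n$, and two applications of Lemma~\ref{lem:dom} give $F\ind_kF_n$. The second assertion follows from Lemma~\ref{lem:int}(a).
\end{proof}

\subsection{Binding groups}
Over an algebraically closed field of constants, binding groups take the following concrete form.

\begin{lemma}\label{lem:locus}
Let $B\subseteq L$ be closed fields with the same algebraically closed fixed field $C$. Let $G$ be an algebraic group over $C$, and $u\in G(L)$ with $\sigma(u)u^{-1}\in G(B)$. Then $\loc(u/B)=uH$ for a connected algebraic subgroup $H=H(u/B)$ over $C$.
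\end{lemma}

\begin{proof}
Let $X=\loc(u/B)$. Then $X^\sigma=\sigma(u)u^{-1}X$, so $H:=u^{-1}X$ is $\sigma$-invariant and hence defined over $C$. The condition $xH=X$ on $x$ is closed, is over $B$, and holds of $u$. So it holds on all of $X=uH$, which says that $HH=H$. A closed submonoid of an algebraic group is a subgroup.
\end{proof}

The following is in the spirit of Bia\l ynicki-Birula's strongly normal extensions~\cite{bb}, and of the results announced in~\cite[\S1.13]{ch1}.

\begin{lemma}\label{lem:hull}
Let $E$ be a subfield of an admissible $F$. There is an enlargement, with fixed field $k'$, containing a point $u$ of a connected algebraic group $G$ over $k'$ such that, for $E'=(Ek')^{\alg}$, we have $\sigma'(u)u^{-1}\in G(E')$ and $F^{\inn}\subseteq E'(u)^{\alg}$.
\end{lemma}

\begin{proof}
Let $q$ be the quantifier-free type of the tuple $b$ of Lemma~\ref{lem:int}(b). By~\cite[Proposition~2.11]{km} there is $l\geq1$ such that, for independent realisations $b_0,\dots,b_l$ of $q$, the field $E(b_0,\dots,b_l)$ is generated over $E(b_1,\dots,b_l)$ by fixed elements. This remains true for the powers of $\sigma$. Let $\bar b=(b,b_2,\dots,b_l)$, with $b_2,\dots,b_l$ independent realisations over $F$, and apply Lemma~\ref{lem:enlarge} to $F(\bar b)$.

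Let $t_1,t_2,t_3$ be independent copies of $\bar b$ over $E'$, in a $\sigma'$-field. Comparing each with $l$ further realisations of $q$, independent from everything, we see that any $t_i$ is rational over $E'$, any $t_j$, and fixed elements. Let $g_{ij}$ be corresponding generators over $k'$ for the fixed fields of the $E'(t_i,t_j)$. Then
\[
E'(t_i,t_j)=E'(t_i,g_{ij})=E'(t_j,g_{ij}),
\]
and the fixed field of $E'(t_1,t_2,t_3)$ is generated over $k'$ by any two of $g_{12},g_{23},g_{13}$. So $(g_{12},g_{23})\mapsto g_{13}$ is a birational group law, associativity being seen on a fourth copy. By Weil's theorems~\cite{weil} we may take $g_{12}$ generic in a connected algebraic group $G$ over $k'$, and $t_1$ generic in a right $G$-torsor over $E'$, with $t_2=t_1g_{12}$. The torsor is trivial, so we regard the $t_i$ as points of $G$. As $t_1^{-1}t_2$ is fixed, $\sigma'(t_1)t_1^{-1}=\sigma'(t_2)t_2^{-1}$. By independence this point is in $G(E')$. Let $u$ be the point of $G$ corresponding to $\bar b$.
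\end{proof}

\subsection{One-based types}
We need Fact~\ref{fact:tri}(b) without the additional parameters. Note that if an abelian variety is isogenous to one over $L_1$, and also to one over $L_2$, these being algebraically closed fields, then it has a model over $L_1\cap L_2$. Indeed it has models over both, and one looks at its moduli point for some polarisation.

\begin{lemma}\label{lem:modular}
If $E$ is closed and $\tp(y/E)$ is minimal, one-based and nontrivial, then $S:=\acl(Ey)$ equals $E(z)^{\alg}$ for some $z$ modular over $E$.
\end{lemma}

\begin{proof}
Take $L$ and $h\in A$ as in Fact~\ref{fact:tri}(b), and three independent $S$-conjugates $(L_i,h_i,A_i)$. Then $L_1,L_2,L_3,S$ are independent over $E$. Over $L_{ij}=(L_iL_j)^{\alg}$ the points $h_i,h_j$ are interalgebraic. So, by Fact~\ref{fact:tri}(c), we have $h_j\equiv\alpha_{ij}h_i$ modulo $A_j(L_{ij})$ for a unique quasi-isogeny $\alpha_{ij}$. In particular $A$ has a model over $E$, which we use from the start. Now the $\alpha_{ij}\in\operatorname{End}(A)\otimes\QQ$ are over $E$, and the three pairs have the same quantifier-free type over $E$. So $\alpha_{12}=\alpha_{23}=\alpha_{13}$. As $\alpha_{13}=\alpha_{23}\alpha_{12}$, they are all the identity. Thus $h_1=h_2+e$, with $h_2$ algebraic over $SL_2$ and $e$ algebraic over $L_1L_2$.

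In the language of rings, the type of $L_2$ over $(L_1S)^{\alg}$ is finitely satisfiable in~$E$. Specialising $L_2$ into $E$ gives $h_1=z+e'$ with $z\in A(S)$ and $e'\in A(L_1)$. This $z$ is modular over $L_1$, and hence over $E$. Comparing transcendence degrees, $S=E(z)^{\alg}$.
\end{proof}

\bigskip
\section{Theta systems}\label{sect:theta}

\noindent
Fix a theta system $(W,\psi)$, with the notation of Definition~\ref{def:theta}, and write $\sigma=\psi^*$. We use the following property of the universal vector extension, for which see~\cite{brion}:
\begin{equation}\label{eq:univ}
H^0(A^\natural,\OO)=k,\qquad H^1(A^\natural,\OO)=0.
\end{equation}

By unipotence we can filter $A$, then $T$, and then the vector group acting on $W\to Y$, so that the linear parts act trivially on the successive quotients. This presents $W$, and likewise $W^r$, as the top of a \emph{central tower}. By this we mean a tower of principal bundles under connected commutative groups whose actions commute with $\psi$. We may take the steps of $W$ above $Y$ to be $\Ga$-bundles.

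\subsection{Minimality}
A variety with an automorphism is \emph{minimal} if it has no closed invariant subsets other than itself and the empty set. Then it is smooth, it has no periodic proper subvarieties, and all forward and backward orbits are dense. The next argument is the algebraic form of a classical one about skew products; compare~\cite{furstenberg}.

\begin{lemma}\label{lem:minimal}
Over any algebraically closed extension of $k$, an irreducible closed invariant $X\subseteq W^r$ without nonconstant invariant rational functions is minimal. Moreover $W$ is minimal.
\end{lemma}

\begin{proof}
We prove the first statement for all central towers, by induction on the height. Let $\pi$ be the top bundle, with group $K$. The closure $X'$ of $\pi(X)$ is minimal by induction. Let $Z\subseteq X$ be a minimal nonempty closed invariant set. As $\pi(Z)$ is constructible and invariant, it is all of $X'$. So the $K$-translates of $Z$, which are all minimal, partition $\pi^{-1}(X')$. This gives an invariant constructible map $\pi^{-1}(X')\to K/\operatorname{Stab}(Z)$, which must be constant on a dense open subset of $X$. So $X$ lies in a single translate of $Z$, and $X=Z$.

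In particular $Y$ is minimal. Now let $X\to X'$ be one of the $\Ga$-steps above $Y$, with $X'$ minimal, and choose $Z$ as before. If $Z\neq X$ then its stabiliser is trivial, so $Z\to X'$ is bijective and hence an isomorphism. We obtain an invariant regular function $h$ on $X$ with $h(x+a)=h(x)+a$ for $a\in\Ga$. Its component of $T$-weight zero has the same properties. By~\eqref{eq:univ} that component lies in $\OO(W)^T=k[t]$, which contains no nonconstant invariant. So $Z=X$.
\end{proof}

A \emph{theta subfield} of an admissible field $F$ is a subfield $\Theta=k(w)^{\alg}$, where $w\in W(F)$ satisfies $\sigma w=\psi(w)$ for some theta system. It is \emph{translational} if the system can be chosen so. By minimality $w$ is generic in $W$, and we identify $k(w)$ with $k(W)$. Theta subfields remain such in enlargements, on rescaling $t$.

The central tower shows that, over any closed field $B\supseteq k$, the closure of $B(w)$ is reached in finitely many steps of the form
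\begin{equation}\label{eq:step}
B'\subseteq B'(v)^{\alg},\qquad \sigma v-v\in K(B'),\quad K\text{ a commutative group over }k.
\end{equation}
To see this, measure the next co-ordinate of $w$ from a $B'$-point of its fibre. In particular $\Theta$ is analysable in the fixed field.

\begin{lemma}\label{lem:cover}
Let $K\subseteq\Theta$ be a finite extension of $k(W)$. If $K$ is unramified along every divisor of $W$, as it is when $\sigma(K)\subseteq K$, then $K$ is contained in a difference field $k(W')\subseteq\Theta$ with $W'$ a theta system. If $W$ is translational then so is $W'$.
\end{lemma}

\begin{proof}
If $\sigma(K)\subseteq K$ then equality holds by degrees, so the branch divisor is invariant and hence empty. By purity, $K$ comes from an \'etale cover of $W$. There are finitely many of each degree, so we may enlarge $K$ to be $\sigma$-stable. As $W\to Y$ is a bundle of affine spaces, the cover is $W'=W\times_YY'$ with $Y'\to Y$ \'etale, and the automorphism lifts to $Y'$. The action of $T$ lifts to an isogenous torus, making $Y'$ a torsor over an \'etale cover $A'$ of $A$. The linear parts of the lifted automorphism have the same differentials as before, so they are unipotent. Finally $A'^\natural=A^\natural\times_AA'$. In the translational case $Y'\to Y$ is an isogeny, and translations lift to translations.
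\end{proof}

\subsection{Cohomology}
We have $H^i(W,\OO)=\bigoplus_\chi H^i(A^\natural,L_\chi)\otimes k[t]$, where $\chi$ ranges over the characters of $T$ and $L_\chi$ is the line bundle on $A$ associated to $Y$ and $\chi$. The summands are permuted by $\sigma$ according to $\eta$. As $\eta$ is unipotent, a character is either fixed or has an infinite orbit.

\begin{lemma}\label{lem:coh}
If $\chi$ is fixed, then the $\chi$-summand of $H^1(W,\OO)$ vanishes and $\sigma-1$ is surjective on the $\chi$-summand of $\OO(W)$. In particular $H^1(W,\OO)$ has no nonzero invariants.
\end{lemma}

\begin{proof}
The direct image of $\OO_{A^\natural}$ on $A$ is an increasing union of iterated extensions of $\OO_A$. So if $L_\chi$ has no cohomology on $A$, both summands vanish.

Otherwise $L_\chi$ is the pullback of a nondegenerate bundle $L'$ on $A'=A/K(L_\chi)^0$; see~\cite[Chapter~3]{bl}. Since $\psi$ preserves $L_\chi$, it induces an affine automorphism of $A'$ preserving $L'$. The set of $a\in A'$ for which $x\mapsto2a-x$ preserves $L'$ is finite, nonempty and invariant. By minimality $A'=0$, and $L_\chi$ is trivial. By~\eqref{eq:univ} the $H^1$ summand vanishes, and the $H^0$ summand is $k[t]e$ with $\sigma e=\lambda e$ for some $\lambda\in k^\times$. On this space $\sigma-1$ is surjective, whatever $\lambda$ is.
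\end{proof}

\subsection{Addition laws}

\begin{lemma}\label{lem:addition}
There is $d_0$ such that, for each $r$, the points $(w,\sigma^nw,\dots,\sigma^{rn}w)$ with $n\in\ZZ$ all lie on one subvariety of $W^{r+1}$ over $k$ of dimension at most $d_0$.
\end{lemma}

\begin{proof}
The point $w$ is determined by $t$, its image $z\in A^\natural$, and $\dim T$ rational $T$-eigenfunctions on $Y$. It suffices to show that these satisfy, with respect to $\sigma^n$, a rational recurrence that does not depend on $n$. For large $e$ the operator $(\sigma-1)^e$ kills $t$ and $z$, and hence so does its multiple $(\sigma^n-1)^e$.

Let $y$ be an eigenfunction. Its divisor is the pullback of a divisor $D$ on $A$. Identify $A^e$, through initial terms, with the group of sequences in $A$ whose $e$-th difference vanishes. Let $\epsilon_j:A^e\to A$ give the $j$-th term. Then $\epsilon_j$ is surjective and is polynomial in $j$ of degree less than $e$. By the theorem of the cube, the class of $\epsilon_j^*D$ is polynomial in $j$ of degree less than $2e$. So
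\[
\sum_{j=0}^{2e}(-1)^j\binom{2e}{j}\epsilon_j^*D=\dv f
\]
for some $f\in k(A^e)$. If $a\in A$ is the image of $w$, it follows that
\[
y^{(\sigma^n-1)^{2e}}\big/f(a,\sigma^na,\dots,\sigma^{(e-1)n}a)
\]
is a unit on $Y$. Units modulo constants embed in the character lattice of $T$, so all units are killed by $(\sigma^n-1)^{\dim T+1}$. Applying this operator gives the recurrence.
\end{proof}

\bigskip
\section{The structure theorem}\label{sect:structure}

\noindent
In \S\S\ref{ss:comm}--\ref{ss:ob} we fix an admissible field $F$, a theta subfield $\Theta=k(W)^{\alg}$, and a sparse tuple $\n$ of length $r\geq2$. We set $B=B(\Theta)$.

\subsection{Commutative cocycles}\label{ss:comm}
Let $A_0$ be $\Ga$, $\Gm$, or a simple abelian variety over~$k$. We write it additively unless we know it is $\Gm$.

\begin{proposition}\label{prop:cocycle}
Suppose finitely many $y_l\in A_0(F)$ satisfy $c_l:=\sigma y_l-y_l\in A_0(\Theta)$ and
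\[
R:=\sum_la_l\,(y_l)_{n_{i(l)}}\in A_0(B).
\]
Here, if $A_0=\Ga$, the $a_l$ are in $C$, and those with a given value of $i(l)$ are linearly independent over $k$. Otherwise $l=i(l)$ ranges over $1,\dots,r$ and $a_l=1$.

Then each $y_l$ is rational over some theta subfield $\Theta'\supseteq\Theta$ of an enlargement. If $\Theta$ is translational and $\n$ is free, then $\Theta'$ can be taken translational.
\end{proposition}

The proof compares contributions along orbits of $\sigma$, as one does with poles in the theory of linear difference equations~\cite{vdps}. We do this three times: for ramification, for poles, and for torus weights.

\begin{proof}
We are free to multiply all the $y_l$ by a positive integer, and to add points of $A_0(\Theta)$ to them.

Let $J=\loc(w_{n_1},\dots,w_{n_r}/C)\subseteq W_C^r$, so that $B=C(J)^{\alg}$. By \L o\'s's theorem, $J$ is also the Zariski closure of the set of $(\psi^{n_1}x,\dots,\psi^{n_r}x)$ with $x\in W(C)$. It is invariant, and $C(J)\subseteq F^*$ has fixed field $C$. So $J$ is minimal by Lemma~\ref{lem:minimal}. The projections $p_i:J\to W_C$ are generically smooth, and therefore smooth by minimality. We also write $p_i^*$ for $\sigma^{n_i}:\Theta\to B$. Our hypothesis gives
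\begin{equation}\label{eq:cob}
\sigma R-R=\sum_la_l\,p_{i(l)}^*c_l .
\end{equation}

We make two observations. The first is seen by looking at the two ends of the support of $R$ in an orbit.
\begin{itemize}
\item[$(*)$] If $\sigma$ permutes the summands of a direct sum, then an element $\sigma R-R$ cannot have exactly one nonzero component in an infinite orbit of summands.
\item[$(**)$] For each prime divisor $D$ of $W$ over $k$, and each $i$, there is a component $D^{(i)}$ of $p_i^{-1}(D)$ that is not contained in $p_j^{-1}(D')$ for any $j\neq i$ and any prime divisor $D'$ over $k$.
\end{itemize}
To prove $(**)$, let $\xi$ be the generic point of $D$. The $k(D)^*$-point $(\psi^{n_j-n_i}\xi)_j$ lies on $p_i^{-1}(D)$; let $D^{(i)}$ be a component through it. If $D^{(i)}\subseteq p_j^{-1}(D')$ then $\psi^mD=D'$ for infinitely many $m\in\ZZ$. So $D$ is periodic, contrary to the minimality of $W$.

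\medskip\noindent\emph{Step 1: ramification.}
Decompose $A_0(\Theta)\otimes\QQ$ into isotypic components under $\gal(\Theta/k(W))$. They are indexed by irreducible rational representations $\pi$ with finite image, and are permuted by $\sigma$. Call $\pi$ ramified if the extension it cuts out ramifies along some divisor of $W$. Such $\pi$ have infinite orbits. Modifying the $y_l$, we may assume that the ramified components of all the $c_l$ belong to one fixed set of orbit representatives.

The field $\Theta_{n_i}$ is linearly disjoint over $k(w_{n_i})$ from $k(W)^*$, which contains $C(J)$. So $p_i^*$ induces a surjection $\gal(B/C(J))\to\gal(\Theta/k(W))$. Thus distinct $\pi$ pull back to distinct irreducible representations $\pi^{(i)}$, compatibly with $\sigma$. As $p_i$ is smooth, the branch divisor of $\pi^{(i)}$ is the preimage of that of $\pi$. By $(**)$, if $\pi$ is ramified then the orbit of $\pi^{(i)}$ contains no pullback along $p_j$ with $j\neq i$. Applying $(*)$ to~\eqref{eq:cob} in $A_0(B)\otimes\QQ$, we find that the $\pi^{(i)}$-component of $\sum_{i(l)=i}a_lp_i^*c_l$ is zero. Since $C$ and $\Theta_{n_i}$ are linearly disjoint over $k$, the $\pi$-component of each $c_l$ is zero.

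So multiples of the $c_l$ are rational over an unramified extension. By Lemma~\ref{lem:cover} we may replace $W$ by a cover, redefine $J$ accordingly, and assume $c_l\in A_0(k(W))$. By~\eqref{eq:cob}, the sum of the nontrivial isotypic components of $R$ is now fixed by $\sigma$. It therefore lies in $A_0(C)\otimes\QQ$, and so vanishes. After one more multiplication, $R\in A_0(C(J))$.

\medskip\noindent\emph{Step 2: abelian varieties.}
Suppose $A_0$ is an abelian variety, and write $y=y_l$ and $c=c_l$. We may assume $y\notin A_0(\Theta)$. By Lemma~\ref{lem:locus} and simplicity, $y$ is then generic over $\Theta$. The rational map $c:W\dto A_0$ factors through an affine map $A\to A_0$. So $\sigma$ induces a unipotent automorphism of the $T$-torsor $Y'=Y\times A_0$ over $A\times A_0$. It has no nonconstant invariants because $k(Y')\subseteq F$. Lift $c$ to an affine map $c^\natural:A^\natural\to A_0^\natural$. Adjoin to $F$ a generic point $z'$ of the fibre of $A_0^\natural$ over $y$, with $\sigma z'=z'+c^\natural(z)$, where $z$ is the image of $w$ in $A^\natural$. In the enlargement given by Lemma~\ref{lem:enlarge}, the point $(w,z')$ generates the required $\Theta'$.

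\medskip\noindent\emph{Step 3: poles.}
From now on $A_0$ is $\Ga$ or $\Gm$. Say that a point of $A_0(k(W))$ is regular along $D$ if it lies in $A_0(\OO_{W,D})$, and similarly on $J$. Apply $\sum_{|m|\leq M}\sigma^m$ to~\eqref{eq:cob}. The left side becomes $\sigma^{M+1}R-\sigma^{-M}R$. For large $M$ this is regular along $D^{(i)}$, because $D^{(i)}$ is not periodic. The terms on the right with $i(l)\neq i$ are regular there by $(**)$. Using the linear independence of the $a_l$, we conclude that for each $c=c_l$ and each $D$,
\begin{equation}\label{eq:orbitsum}
\sum_{|m|\leq M}\sigma^mc\ \text{ is regular along $D$ for all large $M$.}
\end{equation}

Let $\Delta_D$ be the class of $h_M:=\sum_{m=1}^M\sigma^{-m}c$ in $A_0(k(W))/A_0(\OO_{W,D})$, for large~$M$. It is zero if all $\sigma^mc$ with $m<0$ are regular along $D$. By~\eqref{eq:orbitsum} it is also zero if all $\sigma^mc$ with $m\geq0$ are. Hence $\Delta=(\Delta_D)_D$ has finite support. By construction, $\sigma\Delta-\Delta$ is the class of $c$.

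\medskip\noindent\emph{Step 4: the multiplicative group.}
Here $\Delta$ is a divisor. As $\pic(A)\to\pic(W)$ is surjective, after dividing $y$ by an element of $k(W)$ we may assume that $\Delta$ is the pullback of a divisor $D_A$ on $A$. Then $\dv c=\psi^*\Delta-\Delta$ is also pulled back from~$A$. So $c$ is a unit on the generic fibre of $W\to A$, and is therefore a $T$-eigenfunction in $k(Y)$. Let $Y'\to Y$ be the pullback of the $\Gm$-torsor associated to $D_A$, whose tautological co-ordinate has divisor the pullback of $D_A$. By the formula for $\dv c$, the rule $y\mapsto cy$ defines a unipotent automorphism of the $(T\times\Gm)$-torsor $Y'\to A$. If $y\notin\Theta$ then $k(Y')=k(Y)(y)\subseteq F$, and we take $\Theta'=\Theta(y)^{\alg}$.

\medskip\noindent\emph{Step 5: the additive group.}
We show that every $y_l$ is in $\Theta$. The principal part of $h_M$ is $\Delta-\sigma^{-M}\Delta$. As backward orbits are dense, each point of $W$ avoids the support of $\sigma^{-M}\Delta$ for some $M$. So $\Delta$ is locally the principal part of a rational function, and it defines a class in $H^1(W,\OO)$. This class is invariant, hence zero by Lemma~\ref{lem:coh}. Thus $\Delta$ is the principal part of some $h\in k(W)$. Subtracting $h$ from $y$, we may assume that each $c_l\in\OO(W)$.

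By Lemma~\ref{lem:coh} again, we may further modify the $y_l$ so that the $c_l$ have no components of fixed weight, and so that their other weights belong to one fixed set of orbit representatives. By~\eqref{eq:cob} the polar divisor of $R$ is invariant, so $R\in\OO(J)$.

The group $T(C)$ acts on $J$ through $s\mapsto(\eta^{n_1}s,\dots,\eta^{n_r}s)$, by our second description of $J$. The action factors through a diagonalisable group, so $\OO(J)$ is a direct sum of weight spaces, and these are permuted by $\sigma$. The map $p_i^*$ takes weight $\chi$ to weight $\chi\eta^{n_i}$. If $\chi\eta^{n_i+m}=\chi'\eta^{n_j}$ with $i\neq j$ and $m\in\ZZ$, then $\chi\eta^{m'}=\chi'$ for infinitely many $m'\in\ZZ$, so that $\chi$ is fixed. Hence $(*)$ applies to~\eqref{eq:cob}, and shows that $\sum_{i(l)=i}a_lp_i^*c_l=0$ for each $i$. So all $c_l=0$, and the modified $y_l$ lie in $k$.

\medskip\noindent\emph{Step 6: the translational case.}
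Suppose $\Theta$ is translational and $\n$ is free. Then $W$ is a commutative group and $\psi$ is translation by some $\delta$ generating a dense subgroup. We have $w_{n_i}=w+n_i\delta$ and $C(J)=C(w)$. We must check that the $Y'$ of Steps~2 and~4 is a semiabelian variety with a translation.

In Step 2, write $c_i=\alpha_i+e_i$ with $\alpha_i:W\to A_0$ a homomorphism and $e_i\in A_0(k)$. Likewise $R$ is a homomorphism $\beta$, necessarily over $k$, plus a constant. Then~\eqref{eq:cob} says that $\sum\alpha_i=0$ and that $\sum n_i\alpha_i(\delta)=\beta(\delta)-\sum e_i$ is standard. For any linear functional $\ell$ on $A_0(k)\otimes\QQ$, the rationals $\ell(\alpha_i\delta)$ therefore sum to zero, and $\sum n_i\ell(\alpha_i\delta)$ is standard. By freeness they all vanish. So $\alpha_i(\delta)$ is torsion, $\alpha_i=0$, and $c_i$ is constant.

In Step 4, normalise all the $y_i$ as there, and let $\chi_i$ be the weight of $c_i$. By~\eqref{eq:cob} the part of $\dv R$ that is not $T$-stable is invariant under $\psi$, hence zero. So $R$ is an eigenfunction, say of weight $\chi$, and $\sum\chi_i=0$. For standard $n$, the function $\sigma^n(y_i)/y_i$ has weight $n\chi_i$. By \L o\'s's theorem, applied to $R=\prod(y_i)_{n_i}$, the standard element $\prod y_i$ is an eigenfunction of weight $\chi-\sum n_i\chi_i$. So $\sum n_i\chi_i$ is standard, and all $\chi_i=0$ by freeness. Thus $c_i\in k(A)$, and the class of $D_A$ is invariant under a dense group of translations. It therefore lies in $\pic^0(A)$, and $Y'$ is semiabelian. Its automorphism commutes with the torus and covers a translation, so it is a translation.
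\end{proof}

\subsection{Internal extensions}

\begin{proposition}\label{prop:galois}
Let $G$ be a connected algebraic group over $k$, and let $u\in G(F)$ satisfy $\sigma(u)u^{-1}\in G(\Theta)$. Suppose $u$ is generic in $G$ over every theta subfield $\Theta'\supseteq\Theta$ of every enlargement. Then $\Theta$ controls $S:=\Theta(u)^{\alg}$ at $\n$. If $\Theta$ is translational and $\n$ is free, the hypothesis is needed only for translational $\Theta'$.
\end{proposition}

\begin{proof}
By hypothesis $S\ind_\Theta\Theta'$ for all such $\Theta'$. So whenever Proposition~\ref{prop:cocycle} applies to points $y_l\in A_0(S)$, these points lie in $A_0(\Theta)$.

We first show that $I(S)\subseteq\Theta$. Write $I(S)=k(g)^{\alg}$ as in~\eqref{eq:kron}, and let $g_0$ be a $\Theta$-point of $\loc(g/\Theta)$. Then $g-g_0$ is generic in $H(g/\Theta)$. If this group is nontrivial, it has a quotient $A_0$ as in \S\ref{ss:comm}; let $y\notin A_0(\Theta)$ be the image of $g-g_0$. Then $\sigma y-y\in A_0(\Theta)$. As $g_{n_2}-g_{n_1}$ is a $C$-point, $y_{n_2}-y_{n_1}\in A_0(B)$. This contradicts the previous paragraph.

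Let $H=H(u_{n_1},\dots,u_{n_r}/B)\subseteq G_C^r$. It projects onto each factor, and we must show that it is everything. Suppose not, and let $j$ be least such that $H$ does not project onto the first $j$ factors. By Goursat's lemma, $G_C^{j-1}$ and the $j$-th factor have a common nontrivial quotient $Q$ such that the two maps $H\to Q$ agree. Passing to a further quotient, we may assume that $Q$ is a simple linear group of adjoint type, or is $\Ga$, $\Gm$, or a simple abelian variety.

Suppose $Q$ is noncommutative. Then $G_C^{j-1}\to Q$ factors through one co-ordinate, say the $i$-th. Let $B_{ij}=(C\Theta_{n_i}\Theta_{n_j})^{\alg}$. As $I(S)\subseteq\Theta$, Proposition~\ref{prop:pairs} gives $H(u_{n_i},u_{n_j}/B_{ij})=G_C^2$. Now $B$ is reached from $B_{ij}$ by steps of the form~\eqref{eq:step}. At such a step, the new group of $(u_{n_i},u_{n_j})$ is the identity component of the kernel of $H(u_{n_i},u_{n_j},v/B')\to K$, and so it contains the derived subgroup of the old group. Hence the image of $H$ in $G_C^2$ contains a term of the derived series, and maps onto $Q^2$. But it maps into the diagonal of $Q^2$, a contradiction.

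So $Q$ is commutative, and there is a nonzero homomorphism $\sum\alpha_i:G_C^r\to Q$ that kills $H$. Then $\sum\alpha_i(u_{n_i})\in Q(B)$. If $Q$ is semiabelian, then $Q$ and the $\alpha_i$ descend to $k$, and Proposition~\ref{prop:cocycle} applies to $y_i=\alpha_i(u)$. If $Q=\Ga$, write each $\alpha_i$ as $\sum a_l\beta_l$, with $\beta_l:G\to\Ga$ nonzero homomorphisms over $k$ and $a_l\in C$ linearly independent over $k$. Then Proposition~\ref{prop:cocycle} applies to $y_l=\beta_l(u)$. In both cases some $y_l$ is generic over $\Theta$, which is again a contradiction.
\end{proof}

\subsection{One-based extensions}\label{ss:ob}

\begin{proposition}\label{prop:ob}
Let $S=F^{\ob}$, taken over $\Theta$. Then $\Theta$ controls $S$ at $\n$.
\end{proposition}

\begin{proof}
Choose independent one-based minimal tuples generating $S$ over $\Theta$. If the conclusion fails, their images under the $\sigma^{n_i}$ are dependent over $B$. Let $\{(y_l)_{n_{i(l)}}\}$ be a minimal dependent subset. It involves at least two values of $i$.

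Suppose it has two elements, $y_{n_i}$ and $y'_{n_j}$. Over $\Theta_{n_i}\Theta_{n_j}$ this pair is one-based, while $B$ is analysable in the fixed field. So the pair is already dependent over $\Theta_{n_i}\Theta_{n_j}$. This contradicts $F_{n_i}\ind_kF_{n_j}$.

So it has at least three elements, and the types of the $y_l$ are nontrivial. By Lemma~\ref{lem:modular} we may assume $y_l\in A_l$ is modular over $\Theta$. By Fact~\ref{fact:tri}(c), the locus of our subset over $B$ is a coset of a proper subgroup of $\prod(A_l)_{n_{i(l)}}$. Let $A_0$ be the quotient. By minimality of the subset, each factor maps isogenously onto $A_0$. By~\eqref{eq:meet} and the remark before Lemma~\ref{lem:modular}, we may take $A_0$ over $k$. The isogenies are then the transforms of isogenies $\beta_l:A_l\to A_0$ over $\Theta$.

Let $\zeta_i$ be the class of $\sum_{i(l)=i}\beta_l(y_l)$ in the $\QQ$-vector space $A_0(S)/A_0(\Theta)$. These classes are not all zero. Since $B\subseteq\Theta^*$, \L o\'s's theorem gives
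\begin{equation}\label{eq:sum}
\sum_i\sigma^{m_i}\zeta_i=0
\end{equation}
for tuples $(m_i)\in\ZZ^r$ with arbitrarily large gaps. By modularity, $\sigma$ acts on the class of $\beta_l(y_l)$ as an element of $\operatorname{End}(A_0)\otimes\QQ$, and $\sigma$ commutes with this algebra. So the $\zeta_i$ generate a finite-dimensional $\sigma$-stable subspace. Let $\lambda$ be an eigenvalue of $\sigma$ on it. Then $\lambda$ is not a root of unity: otherwise there would be $x\in A_0(S)\setminus A_0(\Theta)$ with $\sigma^mx-x\in A_0(\Theta)$ for some $m\geq1$, and such an $x$ is internal to the fixed field over $\Theta$.

Choose a nonzero functional $\ell$ on this subspace, with algebraic values, such that $\ell\sigma=\lambda\ell$. Then~\eqref{eq:sum} gives $\sum\lambda^{m_i}\ell(\zeta_i)=0$, with the $\ell(\zeta_i)$ not all zero. By Kronecker's theorem there is an absolute value for which $|\lambda|>1$. When the gaps are large, one term of the sum dominates all the others. This is a contradiction.
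\end{proof}

\subsection{The theorem for difference fields}
The following makes no rationality assumption, so it covers algebraic correspondences as well as rational maps.

\begin{theorem}\label{thm:field}
Let $F$ be admissible.
\begin{itemize}
\item[(a)] $\nil(F)$ controls $F$ at every sparse tuple, and is contained in a theta subfield of an enlargement.
\item[(b)] $I(F)$ controls $F$ at every free tuple.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Some enlargement has a theta subfield: adjoin $t$ with $\sigma t=t+1$. Among all theta subfields $\Theta$ of all enlargements, choose one minimising $\trdeg(F\Theta/\Theta)$, and let $L=(F\Theta)^{\alg}$. Then
\begin{equation}\label{eq:sated}
L\ind_\Theta\Theta'\quad\text{for every theta subfield $\Theta'\supseteq\Theta$ of an enlargement of $L$.}
\end{equation}

We claim that $\Theta$ controls $L$ at each sparse $\n$. Form $L^{\inn}$ and $L^{\ob}$ over $\Theta$. Lemma~\ref{lem:hull} gives a point $u$ such that $L^{\inn}$ is algebraic over $u$ and the extension of $\Theta$ by constants. In a further enlargement, choose a theta subfield $\Theta'\supseteq\Theta$ over which $u$ has least transcendence degree. By Lemma~\ref{lem:locus}, after multiplying $u$ on the left by a $\Theta'$-point we may assume that $u$ is generic in the group $H(u/\Theta')$. Now Proposition~\ref{prop:galois} applies, and $\Theta'$ controls a field containing $L^{\inn}$. By~\eqref{eq:sated} and Lemma~\ref{lem:mono}, $\Theta$ controls $L^{\inn}$. It controls $L^{\ob}$ by Proposition~\ref{prop:ob}. By orthogonality it controls $S=(L^{\inn}L^{\ob})^{\alg}$.

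In the independent family $S_{n_1},\dots,S_{n_r}$ over $B(\Theta)$ we now replace each $S_{n_i}$ by $L_{n_i}$, one at a time. At each stage $S_{n_i}$ is independent over $\Theta_{n_i}$ from $B(\Theta)$ together with the other members. By Lemma~\ref{lem:dom}, so is $L_{n_i}$. Thus the family remains independent, and the claim is proved.

Applying the claim to the tuples $(n,2n,\dots,rn)$, with $n$ infinite, shows that $\nil(F)\subseteq\Theta$. By Lemma~\ref{lem:mono} it remains to see that $F\ind_{\nil(F)}\Theta$. Let $\sigma^m$ be the power used in the enlargement. Any $b$ in the canonical base of $\Theta$ over $F$ lies in a compositum of finitely many conjugates of the $\sigma^m$-field $\Theta$. By Lemma~\ref{lem:addition}, for each $n\in\ZZ^*$ the $b_{jmn}$, $j\in\ZZ$, generate a field of finite transcendence degree. Applying $\sigma^n,\dots,\sigma^{(m-1)n}$, so do the $b_{jn}$. Hence $b\in\nil(F)$, as required.

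(b) Repeat the argument with translational theta subfields and free tuples. By~\eqref{eq:kron}, $I(F)_n$ is algebraic over $C\,I(F)$, so control at $(0,n)$ gives $I(F)\subseteq\Theta$. The canonical base of $\Theta$ over $F$ lies in a compositum of translational theta fields. It is therefore almost internal to the fixed field, and so contained in $I(F)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:class}}
Let $K=k(V)$ and $F=K^{\alg}$. We need to descend from $F$ to $K$.

\begin{lemma}\label{lem:descent}
If $E$ is $\nil(F)$ or $I(F)$, then $E$ is algebraic over $E\cap K$.
\end{lemma}

\begin{proof}
Let $K_\infty=\bigcup_j\sigma^{-j}K$. Let $a\in E$ have degree $e$ over $K_\infty$, and let $b$ be a coefficient of its minimal polynomial. It suffices to show that $b\in E$, for then $\sigma^ja$ is algebraic over $E\cap K$ for all large $j$, and we apply this to a transcendence basis of $E$.

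Fix an infinite $n$. Let $n_i=in$ in the first case, and let $n_i=n^i$, which gives free tuples, in the second. Then $a_{n_1},\dots,a_{n_r}$ have transcendence degree over $C$ at most some $d$ independent of $r$. Given any $r$ elements of degree $e$ over $K_\infty$, a random choice shows that there are $s$ elements of $\gal(F/K_\infty)$ that between them carry each of these to each of its conjugates, provided $re(1-1/e)^s<1$. So we can take $s=O(\log r)$. By \L o\'s's theorem there are field automorphisms $\gamma_1,\dots,\gamma_s$ of $F^*$ over $C$ such that every $b_{n_i}$ lies in the field generated by the $\gamma_l(a_{n_i})$. Thus $b_{n_1},\dots,b_{n_r}$ have transcendence degree at most $sd$, which is less than $r$ for large $r$. By Theorem~\ref{thm:field}, $b\in E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The nilfactor $N$ has function field $K_0=\nil(F)\cap K$. The extension $K/K_0$ is regular, and $K_0^{\alg}=\nil(F)$ by Lemma~\ref{lem:descent}. Let $e_1,\dots,e_s$ be a $K_0$-basis for the span in $K$ of the monomials of degree at most $D$. Expanding in this basis, any $P$ of degree at most $D$ can be written as
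\[
P(x_1,\dots,x_r)=\sum_\lambda P_\lambda(\nu x_1,\dots,\nu x_r)\,e_{\lambda_1}(x_1)\cdots e_{\lambda_r}(x_r),
\]
with the $P_\lambda$ in a fixed finite-dimensional subspace of $K_0^{\otimes r}$. If every $P_\lambda$ vanishes at $(\phi_N^{n_1}z,\dots,\phi_N^{n_r}z)$ for generic $z$, then $P$ is a relation at $\n$ that comes from $N$.

Suppose there is a counterexample for each $M$, and take their ultraproduct. We obtain a sparse $\n$ and a nontrivial linear relation, with coefficients in $B(\nil(F))$, among the products $(e_{\lambda_1})_{n_1}\cdots(e_{\lambda_r})_{n_r}$. But by Theorem~\ref{thm:field}(a), each $\sigma^{n_i}K$ is algebraically independent over $\sigma^{n_i}K_0$ from the compositum of $B(\nil(F))$ with the other $\sigma^{n_j}K$. By regularity it is linearly disjoint from that compositum. So the products are linearly independent, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
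Assume (i). By Theorem~\ref{thm:field}(a), $K$ lies in a theta subfield $k'(W)^{\alg}$ of an enlargement. The compositum of $K$ and $k'(W)$ is a finite difference field extension of $k'(W)$. Now (iii) follows from Lemma~\ref{lem:cover}.

Assume (iii), and let $a\in K$. Split the tuple $(a\circ\phi^{jn})_{0\leq j\leq r}$ according to the residue of $j$ modulo $m$. By Lemma~\ref{lem:addition} each piece lies on a variety of dimension at most $d_0$ that does not depend on $n$. So for $r\geq md_0$ a single nonzero polynomial over the extension field vanishes on all these tuples. Expanding its coefficients in a $k$-basis gives (ii). That (ii) implies (i) is clear.
\end{proof}

\bigskip
\section{Some applications}\label{sect:applications}

\subsection{Times without linear structure}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $N_1$ be the factor with function field $I(F)\cap K$. By Lemma~\ref{lem:descent} and~\eqref{eq:kron}, it is in equivariant generically finite correspondence with a translation on a commutative group. So $N_1^2$ has $\dim N_1$ algebraically independent invariant functions, and $N_1$ is birationally translational by~\cite[Corollary~A]{bms}. The function field of any translational factor lies in $I(F)$, so $N_1$ is the maximal one. Now repeat the proof of Theorem~\ref{thm:main} with $N_1$ in place of $N$. The ultraproduct of a sequence of counterexamples is a free tuple, and Theorem~\ref{thm:field}(b) applies.
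\end{proof}

\subsection{Mixing of all orders}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Suppose the nilfactor has positive dimension. By Theorem~\ref{thm:field}(a) its generic type is analysable in the fixed field, for some iterate $\phi^m$. So the generic type of $(V,\phi^m)$ is nonorthogonal to the fixed field. By~\cite[Corollary~5.4]{km}, $(V^2,\phi^m)$ has a nonconstant invariant rational function, and then so does $(V^2,\phi)$. Hence (i) implies that the nilfactor is a point. Only the zero function comes from a point, so Theorem~\ref{thm:main} gives (ii).

Conversely, let $f/g$ be a nonconstant invariant function on $V^2$, with $f$ and $g$ polynomial functions. On the graph of $\phi^n$, either $g$ vanishes, or $f/g$ restricts to an invariant function on $V$ and so is a constant $c_n$. Thus $g$ or $f-c_ng$ is a nonzero relation at $(0,n)$, and (ii) fails.
\end{proof}

\subsection{Algebraic points}
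We use $p$-adic interpolation in the following form, which combines the invariant residue disc of Amerik~\cite{amerik} with the theorem of Poonen~\cite{poonen}.

\begin{fact}\label{fact:padic}
Let $k=\QQ^{\alg}$. There are a finite extension $L$ of some $\QQ_p$ over which $(V,\phi)$ is defined, an integer $m\geq1$, and an open immersion of the closed unit polydisc into $V_L^{\operatorname{an}}$, with the following properties. All iterates of $\phi$ are defined on the polydisc, and for each $0\leq b<m$ the co-ordinates of $\phi^{mn+b}(x)$ are given by restricted power series over $L$ in $(n,x)$.
\end{fact}

The argument below is in the spirit of Maulik and Poonen~\cite{mp}.

\begin{proof}[Proof of Theorem~\ref{thm:points}]
By Theorem~\ref{thm:main} it suffices to find a Zariski dense set of $x$ such that, for all $\n\in\NN^r$, the vanishing of $P(\phi^{n_1}x,\dots,\phi^{n_r}x)$ forces $P$ to be a relation at $\n$. For each of the finitely many choices of residues $b_i$, write
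\[
P\big(\phi^{mn_1+b_1}x,\dots,\phi^{mn_r+b_r}x\big)=\sum_\alpha c_\alpha(\n)\,x^\alpha ,
\]
where the $c_\alpha$ form a bounded family in the Tate algebra $L\langle n_1,\dots,n_r\rangle$. The ideal they generate is finitely generated and closed. By the open mapping theorem there are $e$ and $\kappa$ such that
\[
|c_\alpha(\n)|\leq\kappa\max_{|\beta|\leq e}|c_\beta(\n)|\qquad\text{for all $\alpha$ and all $\n\in\ZZ_p^r$.}
\]
We take $e$ and $\kappa$ that serve for all choices of residues, and $e'>e$ with $\kappa|p|^{e'}<|p|^{2e}$.

Consider the $\QQ_p^{\alg}$-points $x$ of the polydisc for which all $|p|^2\leq|x_i|\leq|p|$, and the $|x^\alpha|$ with $|\alpha|<e'$ are distinct modulo $|L^\times|$. They form a nonempty open set. Suppose $x$ is such a point and the $c_\alpha(\n)$ are not all zero. Then the nonzero terms with $|\alpha|<e'$ have distinct absolute values, and the largest of them exceeds all the remaining terms. So the sum is nonzero. If instead all the $c_\alpha(\n)$ vanish, then $P$ is a relation at the tuple $(mn_i+b_i)_i$. Finally, the algebraic points in our open set are Zariski dense in $V$.
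\end{proof}

Special orbits can satisfy identities that the generic orbit does not. For example, the orbit of $(0,1,1,1)$ under
\[
\phi(t,a,b,c)=\big(t+1,\ (t+1)a,\ (t+\tfrac12)b,\ 4c\big)
\]
satisfies $a_{2n}=a_nb_nc_n$ for all $n$, by Legendre's duplication formula. This system has a nontrivial translational factor, which suggests:

\begin{question}
Suppose $(V^2,\phi)$ has no nonconstant invariant rational functions. Does the conclusion of Theorem~\ref{thm:points} hold, with $M$ depending on $x$, for every $x$ whose orbit is Zariski dense?
\end{question}

\begin{thebibliography}{99}

\bibitem{amerik} E.~Amerik, \emph{Existence of non-preperiodic algebraic points for a rational self-map of infinite order}, Math. Res. Lett. 18 (2011).

\bibitem{bgt} J.~Bell, D.~Ghioca and T.~Tucker, \emph{The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. 132 (2010).

\bibitem{bms} J.~Bell, R.~Moosa and M.~Satriano, \emph{On invariant rational functions under rational transformations}, arXiv:2306.11108.

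\bibitem{bb} A.~Bia\l ynicki-Birula, \emph{On Galois theory of fields with operators}, Amer. J. Math. 84 (1962).

\bibitem{bl} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, second edition, Springer, 2004.

\bibitem{brion} M.~Brion, \emph{The coherent cohomology ring of an algebraic group}, arXiv:1204.2628.

\bibitem{acfa} Z.~Chatzidakis and E.~Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{ch1} Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in algebraic dynamics, I}, J. Inst. Math. Jussieu 7 (2008).

\bibitem{ch2} Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in algebraic dynamics, II}, J. Inst. Math. Jussieu 7 (2008).

\bibitem{furstenberg} H.~Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961).

\bibitem{gtz} D.~Ghioca, T.~Tucker and M.~Zieve, \emph{Linear relations between polynomial orbits}, Duke Math. J. 161 (2012).

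\bibitem{hone} A.~Hone, \emph{Elliptic curves and quadratic recurrence sequences}, Bull. London Math. Soc. 37 (2005).

\bibitem{hk} B.~Host and B.~Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

\bibitem{hp} E.~Hrushovski and A.~Pillay, \emph{Weakly normal groups}, Logic Colloquium '85, North-Holland, 1987.

\bibitem{km} M.~Kamensky and R.~Moosa, \emph{Binding groups for algebraic dynamics}, arXiv preprint, 2024.

\bibitem{km2} M.~Kamensky and R.~Moosa, \emph{A transformal transcendence result for algebraic difference equations}, arXiv:2510.16314.

\bibitem{mp} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem{ms} A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. 179 (2014).

\bibitem{pw} D.~Palac\'in and F.~Wagner, \emph{Ample thoughts}, arXiv:1104.0179.

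\bibitem{poonen} B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. London Math. Soc. 46 (2014).

\bibitem{vdps} M.~van der Put and M.~Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.

\bibitem{sy} T.~Scanlon and Y.~Yasufuku, \emph{Exponential-polynomial equations and dynamical return sets}, Int. Math. Res. Not. (2014).

\bibitem{sw} K.~Schmidt and T.~Ward, \emph{Mixing automorphisms of compact groups and a theorem of Schlickewei}, Invent. Math. 111 (1993).

\bibitem{weil} A.~Weil, \emph{On algebraic groups of transformations} and \emph{On algebraic groups and homogeneous spaces}, Amer. J. Math. 77 (1955).

\bibitem{ziegler} T.~Ziegler, \emph{Universal characteristic factors and Furstenberg averages}, J. Amer. Math. Soc. 20 (2007).

\end{thebibliography}

\end{document}
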